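\documentclass{amsart}
\usepackage{amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\vt}{\vartheta}
\newcommand{\cH}{\mathcal H}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Stability of multi-phase solutions]{Long-period limit and stability under localized perturbations of multi-phase solutions for the Benjamin--Ono equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

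\subjclass[2020]{Primary 35Q53, 35B35; Secondary 37K45}
\keywords{Benjamin--Ono equation, periodic traveling waves, multi-phase solutions, localized perturbations, long-period limit}

\begin{abstract}
We study the periodic traveling waves of the Benjamin--Ono equation and, more generally, its quasi-periodic multi-phase solutions. Their nonlinear stability has been known for perturbations with a fixed period. We prove that all of them are stable under localized perturbations on the whole line, up to a modulation of the phases. The gradient of the phases and the distance to the modulated wave are bounded for all time by a constant multiple of the initial perturbation. Neither the wave nor the perturbation needs to be small. We first prove the estimate on tori, in $H^s$ for every $s>-1/2$, with constants independent of the period. We then take the long-period limit along exact periodic solutions. The main tool is a bilinear identity for the resolvent of the Lax operator.
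\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
The Benjamin--Ono equation
\begin{equation}\label{BO}
\del_t u=\del_x\bigl(|D|u-u^2\bigr),\qquad D=-i\del_x,
\end{equation}
for a real function $u(t,x)$ describes long internal waves in a deep stratified fluid \cite{B67,O75}. It has a Lax pair \cite{BK79,N79}, and its Cauchy problem is well understood for decaying and for periodic data. Smooth solutions are global \cite{S79}. On the torus, Molinet \cite{M08} proved global well-posedness in $L^2$, and G\'erard, Kappeler and Topalov \cite{GKT23} reached the sharp range $H^s$, $s>-1/2$. Killip, Laurens and Vi\c{s}an \cite{KLV24} obtained the same range on the line.

Benjamin \cite{B67} found the periodic traveling waves
\begin{equation}\label{wave}
u=h+\frac{k(1-r^2)}{1+r^2-2r\cos k(x-\nu t)},\qquad \nu=2h+k\,\frac{1+r^2}{1-r^2},
\end{equation}
where $h\in\R$, $k>0$ and $0<r<1$. Up to translations there are no other nonconstant ones \cite{AT91}. If $h=0$ and $k\to0$ with $\nu$ fixed, they converge to the algebraic soliton $2\nu/(1+\nu^2(x-\nu t)^2)$. Nonlinear superpositions of the waves \eqref{wave} are called multi-phase solutions. They were constructed by Satsuma and Ishimori \cite{SI79} and by Dobrokhotov and Krichever \cite{DK91}, and in general they are only quasi-periodic in $x$.

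Solitons and multi-solitons are known to be stable; see \cite{BBSSB83,KM09,BKV25}. For the waves \eqref{wave}, linear stability was studied by Spector and Miloh \cite{SM94} and modulational stability by Bronski and Hur \cite{BH14}. Angulo and Natali \cite{AN08} proved orbital stability in $H^{1/2}$ under perturbations with the period of the wave. The Birkhoff coordinates of \cite{GK21,GKT23} extend this to $H^s$, $s>-1/2$, to any fixed multiple of the period, and to the invariant tori of periodic multi-phase solutions.

These nonlinear results concern one torus at a time and give no control as its size grows. In particular, they do not treat a wave train on the line which is disturbed in a bounded region. This problem is of a different nature, because the perturbation can shift the phase by different amounts in different places, and the linearized operator has no spectral gap. For the KdV equation, a linear theory with space-dependent phases was given by Rodrigues \cite{R18}, and nonlinear stability of periodic waves under localized perturbations was proved recently by Bukieda and de Rijk \cite{BdR26}. To our knowledge the problem has remained open for the nonlocal equation \eqref{BO}, even for waves \eqref{wave} of small amplitude. Here we solve it for all multi-phase solutions.

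Our starting point is the work of Hayashi \cite{H19} on the derivative nonlinear Schr\"odinger equation. He recovered the solitons on the line, including the algebraic one, from exact periodic waves in the long-period limit. A parameter of the wave is adjusted to the frequency lattice of each torus, and the estimates are made independent of the size of the torus. We apply this scheme to a stability problem. For \eqref{BO} the torus has two advantages over the line: the constant function is square integrable, and the Hardy space has a shift of multiplicity one.

\subsection{Main results}
We first define the multi-phase solutions. Let $n\ge1$ and
\begin{equation}\label{ab}
a_0<b_1<a_1<\dots<b_n<a_n .
\end{equation}
By interlacing, there is a unit vector $c=(c_0,\dots,c_n)^T$ with all $c_j>0$ such that
\[
\beta(z):=\frac{\prod_{j=1}^n(b_j-z)}{\prod_{j=0}^n(a_j-z)}=\sum_{j=0}^n\frac{c_j^2}{a_j-z}.
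\]
Let $e_0,\dots,e_n$ be the standard basis of $\C^{n+1}$, and set
\[
A=\operatorname{diag}(a_0,\dots,a_n),\qquad \alpha=c^TAc,\qquad d_j=\frac{(A-b_j)^{-1}c}{\sqrt{\beta'(b_j)}} .
\]
For $\vt\in\T^n=(\R/2\pi\Z)^n$ we define
\begin{equation}\label{PhiU}
Z(\vt)=\sum_{j=1}^ne^{i\vt_j}d_je_{j-1}^T,\qquad \Phi=(I-Z)^{-1}c,\qquad U=\alpha-2\re\,(c^TA\Phi).
\end{equation}
We show in Section \ref{sec:3} that $U$ is smooth and that, for any $\vt^0\in\T^n$,
\begin{equation}\label{V}
V(t,x)=U(kx+\omega t+\vt^0),\qquad k_j=b_j-a_{j-1},\quad \omega_j=b_j^2-a_{j-1}^2,
\end{equation}
solves \eqref{BO}. These are the $n$-phase solutions. For $n=1$ we obtain the translates of \eqref{wave}, with $h=-a_1$ and $r=c_1$.

Let $\T_\ell=\R/\ell\Z$. We call $\ell$ \emph{admissible} if $k_j\in\frac{2\pi}{\ell}\Z$ for all $j$. Sobolev norms on $\T_\ell$ are taken with respect to $dx$, without normalization. Our first result is uniform in the period.

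\begin{theorem}\label{thm:1}
Let $s>-1/2$ and $M>0$. There are positive constants $\ell_0$, $C$ and $C_q$ with the following property. Let $\ell\ge\ell_0$ be admissible, let $v_0\in H^s(\T_\ell)$ be real with $\|v_0\|_{H^s}\le M$, and let $u$ be the solution of \eqref{BO} with $u(0)=V(0)+v_0$. Then for every $t\in\R$ there is a smooth map $\theta:\T_\ell\to\T^n$ such that
\begin{equation}\label{main}
\begin{aligned}
\|u(t)-U(kx+\theta(x))\|_{H^s}&\le C\|v_0\|_{H^s},\\
\|\del_x\theta\|_{H^q}&\le C_q\|v_0\|_{H^s}\qquad(q=0,1,2,\dots).
\end{aligned}
\end{equation}
The constants do not depend on $\ell$, $t$ or $\vt^0$, and they are locally uniform in the parameters \eqref{ab}.
\end{theorem}

\begin{remark}
The range $s>-1/2$ is the whole range of well-posedness on the torus. A solution with a short period can be regarded as one with a long period, so Theorem \ref{thm:1} also applies to small perturbations on any admissible torus.
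\end{remark}

Next we consider the whole line, where no condition on $k$ is imposed. By a solution we mean a function $u=V+v$, where $v:\R\to L^2(\R)$ is weakly continuous and satisfies, in the sense of distributions,
\begin{equation}\label{veq}
\del_tv=\del_x\bigl(|D|v-2Vv-v^2\bigr).
\end{equation}

\begin{theorem}\label{thm:2}
Let $V$ be any multi-phase solution, let $s>0$, and let $v_0\in H^s(\R)$ be real. Then \eqref{BO} has a global solution $u$ with $u(0)=V(0)+v_0$ and with the following property. For every $\sigma\in(-1/2,s]$ and $t\in\R$ there is a smooth map $\theta:\R\to\R^n$ such that
\begin{equation}\label{mainline}
\begin{aligned}
\|u(t)-U(kx+\theta(x))\|_{H^\sigma(\R)}&\le C\|v_0\|_{H^\sigma(\R)},\\
\|\del_x\theta\|_{H^q(\R)}&\le C_q\|v_0\|_{H^\sigma(\R)}\qquad(q=0,1,2,\dots).
\end{aligned}
\end{equation}
The constants depend only on the parameters \eqref{ab}, on $\sigma$ and $q$, and on an upper bound for $\|v_0\|_{H^\sigma}$.

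If $s>3/2$, then $u$ and $\del_xu$ are bounded on $\R^2$, and $u$ is the only solution for which these two functions are bounded on every strip $[-T,T]\times\R$.
\end{theorem}

\begin{remark}
Locally in space, no modulation is needed. If $J$ is any interval of length $|J|\ge1$, we can freeze $\theta$ at a point of $J$ and obtain
\[
\sup_{t\in\R}\ \inf_{\vt\in\T^n}\|u(t)-U(kx+\vt)\|_{L^2(J)}\le C|J|\,\|v_0\|_{L^2(\R)} .
\]
For $n=1$ the infimum is over the translates of the wave \eqref{wave}.
\end{remark}

The proof does not use the linearized equation. The spectral measure of the constant function $1$ for the Lax operator $L$ is conserved. For $V$ it consists of atoms at $a_0,\dots,a_n$. For $V+v_0$ it is concentrated at these points up to an error controlled by $v_0$, whatever the period is. Hence at any time $(L-z)^{-1}1$ is close to a rational function of $z$, whose coefficients are $n+1$ unknown functions of $x$. To identify them we use an exact bilinear identity (Proposition \ref{prop:bil}), which is local in $x$ although $L$ is not. It shows that certain pairs of rank-one operators almost coincide on every bounded interval. This produces the phases and leads back to the linear system which defines $\Phi$.

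\subsection{Related problems and remarks}
Several ingredients come from earlier work. We use the framework of G\'erard and Kappeler \cite{GK21} for the Lax operator on the torus, in particular their generating function and the commutation relation with the shift. Formula \eqref{PhiU} is of the same type as their inverse spectral formula. The Hilbert--Schmidt estimate in Lemma \ref{lem:neg} is a version of estimates in \cite{T21,KLV24}. The identity in Proposition \ref{prop:bil} has the form of Hirota's bilinear identity for wave functions. Summing the squares of local distances to an isospectral torus goes back to Damanik, Killip and Simon \cite{DKS10}. The spectral theory of $L$ was used for the stability of multi-solitons in \cite{BKV25}.

We leave some questions open. We do not prove uniqueness on the line for $s\le3/2$, and we do not describe the behavior of $\theta$ as $t\to\pm\infty$. We also do not follow the constants when two of the numbers \eqref{ab} merge, as happens in the soliton limit.

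\subsection{Organization of the paper}
Section \ref{sec:2} collects the facts on the Lax operator that we need. In Section \ref{sec:3} we study the exact solutions \eqref{V}. Theorem \ref{thm:1} is proved in Section \ref{sec:4}, and Theorem \ref{thm:2} in Section \ref{sec:5}. Appendix \ref{sec:A} verifies the time dependence in \eqref{V}, and Appendix \ref{sec:B} proves two lemmas on Sobolev norms.

\section{Preliminaries}\label{sec:2}
Let $\ell\ge1$ and $\kappa=2\pi/\ell$. On $\T_\ell$ we write
\[
\jb{f,g}=\int_0^\ell f\bar g\,dx,\qquad \|f\|^2=\jb{f,f},\qquad [f]=\ell^{-1}\jb{f,1}.
\]
On both $\T_\ell$ and $\R$ we set $\|f\|_{H^s}=\|(1+|D|)^sf\|_{L^2}$. Let $\Pi$ be the projection onto the frequencies $\ge0$, and let $L^2_+$ be its range in $L^2(\T_\ell)$. For a smooth real function $u$ we define on $L^2_+$
\[
T_uh=\Pi(uh),\qquad L_u=D-T_u,\qquad \jb{L_u}=1+|L_u| .
\]
The operator $L_u$ is self-adjoint and bounded below, with compact resolvent and smooth eigenfunctions. We have
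\begin{equation}\label{L1}
L_u1=-\Pi u,\qquad u=2\re\Pi u-[u].
\end{equation}
For $z\notin\spec L_u$ we set
\[
w_z=(L_u-z)^{-1}1,\qquad \beta_u(z)=[w_z].
\]

We use two known facts. First, smooth data on $\T_\ell$ give global smooth solutions of \eqref{BO}, and for $s>-1/2$ the flow extends continuously to $H^s(\T_\ell)$ \cite{S79,GKT23}. Second, smooth solutions satisfy the Lax equation (see \cite{GK21,G23})
\[
\del_tL_u=[P_u,L_u],\qquad P_u=i(T_{|D|u}-T_u^2).
\]

\begin{lemma}\label{lem:cons}
Along a smooth solution, the spectrum of $L_{u(t)}$ and the spectral measure of the vector $1$ are independent of $t$.
\end{lemma}
\begin{proof}
The bounded skew-adjoint operators $P_{u(t)}$ generate unitary operators $\mathcal U(t)$ with $L_{u(t)}=\mathcal U(t)L_{u(0)}\mathcal U(t)^*$. Since $P_u1=-iL_u^21$, we have $\mathcal U(t)^*1=e^{itL_{u(0)}^2}1$.
\end{proof}

Let $S$ be the multiplication by $e^{i\kappa x}$ on $L^2_+$. It is an isometry onto the functions of mean zero, and
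\[
S^*1=0,\qquad S^*L_uS=L_u+\kappa .
\]

\begin{lemma}\label{lem:res}
If $z\notin\spec L_u\cup\spec(L_u+\kappa)$ and $\beta_u(z)\ne0$, then
\begin{equation}\label{res}
(L_u-z)^{-1}-S(L_u+\kappa-z)^{-1}S^*=\frac{\jb{\,\cdot\,,w_{\bar z}}\,w_z}{\ell\,\beta_u(z)} .
\end{equation}
\end{lemma}
\begin{proof}
For $h\in L^2_+$, let $y=(L_u-z)^{-1}h-\jb{h,w_{\bar z}}w_z/(\ell\beta_u(z))$. Then $\jb{y,1}=0$, so $y=Sy'$ for some $y'$. Since $(L_u-z)y-h$ is constant, applying $S^*$ gives $(L_u+\kappa-z)y'=S^*h$.
\end{proof}

The next two lemmas are proved in Appendix \ref{sec:B}. Their constants do not depend on $\ell\ge1$.

\begin{lemma}\label{lem:neg}
Let $-1/2<s\le0$. There is a constant $K_s$ such that, for $\lambda\ge1$,
\begin{equation}\label{HS}
\begin{aligned}
&\|(D+\lambda)^{-1/2}T_v(D+\lambda)^{-1/2}\|_{\HS}\\
&\qquad\le N_\lambda(v):=K_s\lambda^{-1/2-s}\|(|D|+\lambda)^sv\| .
\end{aligned}
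\end{equation}
If $u=u_1+v$ with $\|u_1\|_{L^\infty}\le\lambda/4$ and $N_\lambda(v)\le1/4$, then $L_u+\lambda\ge\lambda/2$ and
\begin{equation}\label{equiv}
\tfrac12\|(D+\lambda)^\sigma h\|\le\|(L_u+\lambda)^\sigma h\|\le2\|(D+\lambda)^\sigma h\|\qquad(|\sigma|\le1/2).
\end{equation}
\end{lemma}

\begin{lemma}\label{lem:pos}
Let $m\ge1$ be an integer and let $u=u_1+v$ with $\|u_1\|_{W^{m-1,\infty}}+\|v\|_{H^{m-1}}\le K$. For $0\le\sigma\le m$, the norms $\|\jb{L_u}^\sigma h\|$ and $\|h\|_{H^\sigma}$ are equivalent, with constants depending only on $m$ and $K$.
\end{lemma}

\section{Exact multi-phase solutions}\label{sec:3}

\subsection{Construction}
Let $Q=I-cc^T$. Each $d_j$ is a unit vector. It is orthogonal to $c$ because $\beta(b_j)=0$, and $(A-b_j)d_j$ is a multiple of $c$. Hence
\begin{equation}\label{QA}
QAQd_j=QAd_j=b_jd_j ,
\end{equation}
and $c,d_1,\dots,d_n$ is an orthonormal basis.

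\begin{lemma}\label{lem:inv}
If $|\zeta_j|\le1$ for all $j$, then $I-\sum_j\zeta_jd_je_{j-1}^T$ is invertible.
\end{lemma}
\begin{proof}
Let $y$ be in the kernel. Then $c^Ty=0$ and $d_j^Ty=\zeta_jy_{j-1}$, so $|y|^2=\sum_j|\zeta_j|^2|y_{j-1}|^2$. This forces $y_n=0$ and $|d_j^Ty|=|y_{j-1}|$. Computing $y^*Ay=y^*QAQy$ in the two bases, we find
\[
\sum_{j=1}^na_{j-1}|y_{j-1}|^2=\sum_{j=1}^nb_j|y_{j-1}|^2 .
\]
Since $b_j>a_{j-1}$, we conclude that $y=0$.
\end{proof}

Thus $G=(I-Z)^{-1}$ is holomorphic in $\zeta_j=e^{i\vt_j}$ near the closed polydisc, and it equals $I$ at $\zeta=0$. Along a line $\vt=kx+\text{const}$, it is a rapidly convergent trigonometric series with constant term $I$, and all its other frequencies are positive. The operators $\Pi$ and $|D|$ act on such series term by term. The vector $\Phi=Gc$ is the unique solution of
\begin{equation}\label{sys}
c^T\Phi=1,\qquad d_j^T\Phi=e^{i\vt_j}\Phi_{j-1}\quad(1\le j\le n).
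\end{equation}
Since $I-ZZ^*=cc^T$ on $\T^n$, we also have
\begin{equation}\label{Poisson}
\Phi\Phi^*=G(I-ZZ^*)G^*=G+G^*-I .
\end{equation}

\begin{proposition}\label{prop:V}
The function $V$ in \eqref{V} solves \eqref{BO} and has mean $-\alpha$. The function $\varphi=\Phi(kx+\omega t+\vt^0)$ has mean $c$, and
\begin{equation}\label{eig}
D\varphi_j-\Pi(V\varphi_j)=a_j\varphi_j\qquad(0\le j\le n).
\end{equation}
\end{proposition}
\begin{proof}
The means are read off from the constant term of $G$. By \eqref{QA},
\[
DZ=QAZ-ZA=[A,Z]-cc^TAZ .
\]
Using $DG=G(DZ)G$ and $ZG=G-I$, we obtain
\begin{equation}\label{DG}
DG=[A,G]-Gc\,c^TA(G-I).
\end{equation}
With $g=c^TA\varphi$, this gives $D\varphi=A\varphi-GAc-(g-\alpha)\varphi$. On the other hand, $V=\alpha-g-\bar g$ and $\bar g\varphi=\varphi\varphi^*Ac$. So \eqref{Poisson} gives $\Pi(V\varphi)=(\alpha-g)\varphi-GAc$, and \eqref{eig} follows. The equation \eqref{BO} is checked in Appendix \ref{sec:A}.
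\end{proof}

\begin{remark}
The formula for $DZ$ also gives $D\log\det(I-Z)=g-\alpha$. Hence $V=-\alpha-2\im\del_x\log\det(I-Z)$. Since $e_p^Td_j=c_p/\bigl((a_p-b_j)\sqrt{\beta'(b_j)}\bigr)$, this is the representation by a determinant of Cauchy type used in \cite{DK91}.
\end{remark}

\subsection{Fundamental properties}
We need the location of the spectrum, and the fact that $\Phi$ determines the phases.

\begin{lemma}\label{lem:spec}
If $\ell$ is admissible, then on $\T_\ell$
\[
\spec L_V\subset\Sigma:=[a_0,b_1]\cup\dots\cup[a_{n-1},b_n]\cup[a_n,\infty).
\]
\end{lemma}
\begin{proof}
By \eqref{sys} and \eqref{eig}, $w_z=\sum_jc_j\varphi_j/(a_j-z)$, and therefore $\beta_V=\beta$. The right-hand side of \eqref{res} has trace $\beta'/\beta$. Let $\mathfrak n(E)$ be the multiplicity of $E$ as an eigenvalue of $L_V$. We integrate \eqref{res} over a small circle around $E$ and take the trace. This shows that $\mathfrak n(E)-\mathfrak n(E-\kappa)$ equals $1$ at the points $a_j$, equals $-1$ at the points $b_j$, and vanishes elsewhere. Since $L_V$ is bounded below,
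\[
\mathfrak n(E)=\#\{j:E\in a_j+\kappa\Z_{\ge0}\}-\#\{j:E\in b_j+\kappa\Z_{\ge0}\}.
\]
As $b_j-a_{j-1}\in\kappa\Z_{>0}$, the contributions of $a_{j-1}$ and $b_j$ cancel unless $a_{j-1}\le E<b_j$.
\end{proof}

\begin{lemma}\label{lem:nondeg}
There is $\gamma>0$, locally uniform in the parameters \eqref{ab}, such that for all intervals $J$ with $|J|\ge1$, all $\vt,\vt'\in\T^n$ and all $j$,
\begin{gather}
\|\Phi_{j-1}(kx+\vt)\|_{L^2(J)}\ge\gamma,\label{low}\\
\gamma\,|e^{i\vt_j}-e^{i\vt_j'}|\le2\,\|\Phi(kx+\vt)-\Phi(kx+\vt')\|_{L^2(J)} .\label{phase}
\end{gather}
\end{lemma}
\begin{proof}
The function $x\mapsto\Phi_{j-1}(kx+\vt)$ is real analytic and has mean $c_{j-1}\ne0$. So its norm in $L^2(0,1)$ is positive. Continuity and compactness give \eqref{low}, because a translation of $J$ only changes $\vt$. If $\Phi$ and $\Phi'$ denote the two functions in \eqref{phase}, then \eqref{sys} gives
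\[
e^{ik_jx}(e^{i\vt_j}-e^{i\vt_j'})\Phi_{j-1}=d_j^T(\Phi-\Phi')-e^{i(k_jx+\vt_j')}(\Phi_{j-1}-\Phi'_{j-1}).
\]
Now \eqref{phase} follows from \eqref{low}.
\end{proof}

\section{Uniform stability on long tori}\label{sec:4}

\subsection{A bilinear identity}
The following identity holds for every smooth real $u$ on $\T_\ell$. It does not contain $\ell$ explicitly, and this is the source of the uniformity in Theorem \ref{thm:1}.

\begin{proposition}\label{prop:bil}
Let $\mu<\mu'$ be real numbers at distance greater than $\kappa$ from $\spec L_u$. Let $\Gamma$ be the boundary of the rectangle $\{\mu\le\re z\le\mu',\ |\im z|\le1\}$, and assume that $\beta_u\neq0$ on $\Gamma$. Then
\begin{equation}\label{bil}
\oint_\Gamma e^{-i(x-y)z}\,\frac{w_z(x)\,\overline{w_{\bar z}(y)}}{\beta_u(z)}\,dz=0\qquad\text{for all }x,y\in\R .
\end{equation}
\end{proposition}
\begin{proof}
Let $E_p$ be the eigenvalues of $L_u$ in $(\mu,\mu')$, with orthonormal eigenfunctions $\psi_p$. By assumption, the eigenvalues of $L_u+\kappa$ in $(\mu,\mu')$ are exactly the numbers $E_p+\kappa$. Fix $\tau\in\R$, multiply \eqref{res} by $e^{-i\tau z}$, and integrate over $\Gamma$. Both sides have continuous kernels, and comparing them gives
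\[
\frac{-1}{2\pi i\ell}\oint_\Gamma e^{-i\tau z}\frac{w_z(x)\overline{w_{\bar z}(y)}}{\beta_u(z)}\,dz
=\bigl(1-e^{i\kappa(x-y-\tau)}\bigr)\sum_pe^{-i\tau E_p}\psi_p(x)\overline{\psi_p(y)} .
\]
This holds for all $x$, $y$ and $\tau$. We take $\tau=x-y$.
\end{proof}

\subsection{Conserved spectral estimates}
In the rest of this section, $s$, $M$, $\ell$ and $u$ are as in Theorem \ref{thm:1}. We assume for now that $v_0$ is smooth, and we set
\[
\eps=\|v_0\|_{H^s}\le M,\qquad L=L_{u(t)},\qquad \varrho(E)=\min_j|E-a_j| .
\]
Constants may depend on $s$ and $M$, and locally uniformly on the parameters \eqref{ab}. They never depend on $\ell$, $t$, $\vt^0$ or $v_0$.

Let $\Lambda_0=[a_0-2,a_0-1]$, and let $\Lambda_j$ be the closed middle third of $[b_j,a_j]$ for $1\le j\le n$. Given points $\mu_j\in\Lambda_j$, we denote by $\Gamma_j$ the boundary of $\{\mu_{j-1}\le\re z\le\mu_j,\ |\im z|\le1\}$, and we set $\Gamma=\Gamma_1\cup\dots\cup\Gamma_n$. Among the points \eqref{ab}, the contour $\Gamma_j$ encloses only $a_{j-1}$ and $b_j$. On $\Gamma$, the quantities $|z-a_j|$ and $|\beta(z)|$ are bounded above and below by positive constants.

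\begin{lemma}\label{lem:data}
There are positive constants $\lambda_0$, $\delta$, $C$ and points $\mu_j\in\Lambda_j$ such that for all $t$:
\begin{enumerate}[\upshape(i)]
\item $L+\lambda_0\ge1$, and $\dist(\mu_j,\spec L)\ge\delta$ for $0\le j\le n$;
\item $\|\jb L^s\varrho(L)1\|\le C\eps$;
\item $|\beta_u(z)-\beta(z)|\le C\eps\ell^{-1/2}$ for $z\in\Gamma$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma \ref{lem:cons}, we may take $t=0$.

(i) We use Lemma \ref{lem:neg} with the exponent $\min\{s,0\}$. Choose $\lambda_0\ge2$ so large that $\|U\|_{L^\infty}\le\lambda_0/4$ and $N_{\lambda_0}(v_0)\le1/4$. Then $L+\lambda_0\ge1$. The operators $X=(L+\lambda_0)^{-1}$ and $X_0=(L_V+\lambda_0)^{-1}$ satisfy $X-X_0=XT_{v_0}X_0$, so \eqref{HS} and \eqref{equiv} give $\|X-X_0\|_{\HS}\le C$. If $\psi$ is a normalized eigenfunction of $L$ with eigenvalue $E\in\Lambda_j$, then Lemma \ref{lem:spec} gives
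\[
\|(X-X_0)\psi\|\ge\dist\bigl((E+\lambda_0)^{-1},\spec X_0\bigr)\ge C^{-1}.
\]
Hence the number of eigenvalues in $\Lambda_j$ is bounded by a constant. We take for $\mu_j$ the midpoint of the longest open subinterval of $\Lambda_j$ which contains none of them.

(ii) By \eqref{eig}, $(L-a_j)\varphi_j=-\Pi(v_0\varphi_j)$. Multiplication by $\varphi_j$ is bounded on $H^s(\T_\ell)$ uniformly in $\ell$, since all its derivatives are bounded. By Lemma \ref{lem:neg} if $s\le0$, and by Lemma \ref{lem:pos} if $s>0$, we obtain
\begin{equation}\label{quasi}
\|\jb L^s(L-a_j)\varphi_j\|\le C\eps .
\end{equation}
Since $1=\sum_jc_j\varphi_j$ and $\varrho(E)\le|E-a_j|$, this proves (ii).

(iii) By (i), the operator $\jb L(L-z)^{-1}$ is uniformly bounded for $z\in\Gamma$. We have
\begin{equation}\label{wz}
w_z-\sum_j\frac{c_j\varphi_j}{a_j-z}=-\sum_j\frac{c_j}{a_j-z}(L-z)^{-1}(L-a_j)\varphi_j .
\end{equation}
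By \eqref{quasi}, the right-hand side has norm at most $C\eps$. We take means and use $[\varphi_j]=c_j$ and $|[f]|\le\ell^{-1/2}\|f\|$.
\end{proof}

Now fix $t$. We divide $\R$ into disjoint intervals $J_0,\dots,J_n$ such that $\varrho(E)=|E-a_j|$ on $J_j$, and we define smooth functions
\[
\Psi_j=c_j^{-1}\mathbf 1_{J_j}(L)1,\qquad R=\sum_jc_j(L-a_j)\Psi_j .
\]
With $\Psi=(\Psi_0,\dots,\Psi_n)^T$, it follows from \eqref{L1} that
\begin{equation}\label{Psi}
c^T\Psi=1,\qquad \Pi u=-c^TA\Psi-R .
\end{equation}
We also write
\[
w_z=W_z+r_z,\qquad W_z=c^T(A-z)^{-1}\Psi .
\]
The remainder $r_z$ is given by the right-hand side of \eqref{wz} with $\Psi_j$ in place of $\varphi_j$. Therefore Lemma \ref{lem:data} yields
\begin{equation}\label{small}
\|\jb L^sR\|+\sup_{z\in\Gamma}\|\jb L^{s+1}r_z\|\le C\eps .
\end{equation}

\subsection{Construction of the phases}
For elements $X,Y$ of a Hilbert space, we denote by $X\otimes\bar Y$ the operator $\jb{\,\cdot\,,Y}X$.

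\begin{lemma}\label{lem:rank}
For any $X$ and $Y$ there is $\vt\in\R$ such that
\[
\|Y-e^{i\vt}X\|\,\max\bigl\{\|Y-e^{i\vt}X\|,\|X\|\bigr\}\le\sqrt2\,\|Y\otimes\bar Y-X\otimes\bar X\|_{\HS}.
\]
\end{lemma}
\begin{proof}
Let $P=\|X\|^2+\|Y\|^2$ and $\rho=|\jb{X,Y}|$. Choose $\vt$ with $\|Y-e^{i\vt}X\|^2=P-2\rho$. The square of the Hilbert--Schmidt norm equals
\[
\|X\|^4+\|Y\|^4-2\rho^2\ge\tfrac12(P-2\rho)(P+2\rho),
\]
and $P+2\rho\ge\max\{P-2\rho,\|X\|^2\}$.
\end{proof}

\begin{proposition}\label{prop:phase}
Let $m\ge0$ be an integer, and assume that
\begin{equation}\label{hyp}
\sup_{z\in\Gamma}\|r_z\|_{H^m}\le C\eps .
\end{equation}
If $\ell_0$ is large enough, there is a smooth map $\theta:\T_\ell\to\T^n$ such that
\[
\|\Psi-\Phi(kx+\theta(x))\|_{H^m}\le C\eps,\qquad \|\del_x\theta\|_{H^q}\le C_q\eps\quad(q\ge0).
\]
\end{proposition}
\begin{proof}
We take $\ell_0$ so large that $\kappa<\delta$ and, by Lemma \ref{lem:data}(iii), $|\beta_u|\ge|\beta|/2$ on $\Gamma$. Then \eqref{bil} holds on each $\Gamma_j$. Let
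\[
x_p=p\,\ell/\lfloor\ell\rfloor,\qquad I_p=[x_{p-1},x_{p+1}],\qquad 1\le p\le\lfloor\ell\rfloor .
\]
Note that $1\le x_{p+1}-x_p\le2$. We set
\[
\eta_p=\eps\ell^{-1/2}+\Bigl(\sum_{j=1}^n\oint_{\Gamma_j}\|r_z\|_{H^m(I_p)}^2\,|dz|\Bigr)^{1/2}.
\]
By \eqref{hyp},
\begin{equation}\label{sum}
\sum_p\eta_p^2\le C\eps^2 .
\end{equation}

\emph{Step 1: residues.} Fix $p$, and let $\cH=H^m(I_p)$. We identify functions on $I_p\times I_p$ with elements of $\cH\otimes\bar\cH$, equipped with the Hilbert--Schmidt norm. Define
\[
X_j(x)=e^{-ia_{j-1}x}\Psi_{j-1}(x),\qquad Y_j(x)=e^{-ib_jx}\,d_j^T\Psi(x).
\]
The rational function $W_z(x)\overline{W_{\bar z}(y)}/\beta(z)$ of $z$ has at most simple poles inside $\Gamma_j$, at $a_{j-1}$ and $b_j$. Since $W_{b_j}=\sqrt{\beta'(b_j)}\,d_j^T\Psi$, the residue theorem gives
\[
\frac1{2\pi i}\oint_{\Gamma_j}e^{-i(x-y)z}\frac{W_z(x)\overline{W_{\bar z}(y)}}{\beta(z)}\,dz
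=Y_j(x)\overline{Y_j(y)}-X_j(x)\overline{X_j(y)} .
\]
We subtract \eqref{bil} and write $e^{-i(x-y)z}=e^{-i(x-x_p)z}\,\overline{e^{-i(y-x_p)\bar z}}$. Multiplication by $e^{-i(x-x_p)z}$ is uniformly bounded on $\cH$ for $z\in\Gamma$, and each $\Gamma_j$ is symmetric under conjugation. Using $\|W_z\|_\cH\le C\|\Psi\|_\cH$, Lemma \ref{lem:data}(iii) and the Cauchy--Schwarz inequality in $z$, we obtain
\begin{equation}\label{err}
\|Y_j\otimes\bar Y_j-X_j\otimes\bar X_j\|_{\HS}\le C\bigl(\eta_p\|\Psi\|_\cH+\eta_p^2+\eps\ell^{-1/2}\|\Psi\|_\cH^2\bigr).
\end{equation}

\emph{Step 2: local phases.} Let $\vt_j^p$ be given by Lemma \ref{lem:rank} for $X_j$ and $Y_j$ in $\cH$. Since $c^T\Psi=1$, we have $\Psi=c+\sum_j(d_j^T\Psi)d_j$. Hence
\[
\bigl(I-Z(kx+\vt^p)\bigr)\Psi=c+\sum_je^{ib_jx}\bigl(Y_j-e^{i\vt_j^p}X_j\bigr)d_j .
\]
The matrix $G(kx+\vt^p)$ has bounded derivatives of all orders by Lemma \ref{lem:inv}. Therefore
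\begin{equation}\label{Delta}
\Delta_p:=\|\Psi-\Phi(kx+\vt^p)\|_\cH\le C\sum_j\|Y_j-e^{i\vt^p_j}X_j\|_\cH .
\end{equation}
We claim that
\begin{equation}\label{local}
\Delta_p\le C\eta_p .
\end{equation}
Since $\|\Psi\|_\cH\le C+\Delta_p$, Lemma \ref{lem:rank}, \eqref{err} and \eqref{Delta} give
\[
\Delta_p^2\le C\bigl(\eta_p(1+\Delta_p)+\eta_p^2+\eps\ell^{-1/2}(1+\Delta_p^2)\bigr).
\]
We enlarge $\ell_0$ so that $CM\ell_0^{-1/2}\le1/4$. Absorbing the terms with $\Delta_p$, we find
\[
\Delta_p^2\le C(\eta_p+\eta_p^2).
\]
Thus there is a constant $\eta_*\in(0,1)$ such that $\eta_p\le\eta_*$ implies $\Delta_p\le\gamma/2$. If $\eta_p>\eta_*$, the last inequality already gives \eqref{local}. If $\eta_p\le\eta_*$, then $\|X_j\|_\cH\ge\gamma/2$ by \eqref{low}, and the right-hand side of \eqref{err} is at most $C\eta_p$. Lemma \ref{lem:rank} then gives $\|Y_j-e^{i\vt_j^p}X_j\|_\cH\le C\eta_p$, and \eqref{local} follows from \eqref{Delta}.

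\emph{Step 3: gluing.} Since $\ell$ is admissible, \eqref{local} holds for all $p\in\Z$ if we extend $\vt^p\in\T^n$ and $\eta_p$ periodically in $p$. Let $\xi^p\in[-\pi,\pi]^n$ represent $\vt^{p+1}-\vt^p$. Applying \eqref{phase} on $I_p\cap I_{p+1}$, we obtain
\[
|\xi^p|\le C(\eta_p+\eta_{p+1}).
\]
Fix a smooth function $\chi$ on $[0,1]$ which equals $0$ near $0$ and $1$ near $1$. We define
\[
\theta(x)=\vt^p+\chi\Bigl(\frac{x-x_p}{x_{p+1}-x_p}\Bigr)\xi^p\qquad(x_p\le x\le x_{p+1}).
\]
This is a smooth map from $\T_\ell$ to $\T^n$. On $[x_p,x_{p+1}]$, each derivative of $\theta$ and each derivative of $\Phi(kx+\theta)-\Phi(kx+\vt^p)$, as well as the latter function itself, is bounded by a constant times $|\xi^p|$. We square, sum over $p$, and use \eqref{local} and \eqref{sum}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:1}}
Let $v_0$ be smooth, and let $m=\lceil s\rceil\ge0$, so that $s\le m<s+1$. Suppose that \eqref{hyp} holds, and take $\theta$ from Proposition \ref{prop:phase}. The mean of $u$ is conserved, so $[u]=-\alpha+[v_0]$. By \eqref{L1} and \eqref{Psi},
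\begin{equation}\label{dec}
v:=u(t)-U(kx+\theta)=v_1-2\re R,
\end{equation}
where $v_1=-2\re c^TA\bigl(\Psi-\Phi(kx+\theta)\bigr)-[v_0]$. The constant function $[v_0]$ has norm at most $\eps$. Hence $\|v_1\|_{H^m}\le C\eps$. It remains to verify \eqref{hyp} and to prove
\begin{equation}\label{R}
\|R\|_{H^s}\le C\eps .
\end{equation}

\emph{Case 1: $s=0$.} Both statements are contained in \eqref{small}.

\emph{Case 2: $s>0$.} We use induction on $m$. The theorem with the exponent $m-1$ writes $u(t)$ as the sum of a function bounded in $W^{m-1,\infty}$ and a function bounded in $H^{m-1}$. So Lemma \ref{lem:pos} applies to $L$ with uniform constants, and \eqref{hyp} and \eqref{R} follow from \eqref{small}.

\emph{Case 3: $-1/2<s<0$.} Here $m=0$, and \eqref{hyp} follows from \eqref{small}. Let $\lambda\ge\max\{\lambda_0,4\|U\|_{L^\infty}\}$, and suppose that $N_\lambda(v)\le1/4$. By \eqref{equiv}, \eqref{small} and $s<0$,
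\begin{equation}\label{boot}
\|(D+\lambda)^sR\|\le2\|(L+\lambda)^sR\|\le2\|(L+\lambda_0)^sR\|\le C\eps,
\end{equation}
with $C$ independent of $\lambda$. By \eqref{dec}, this implies $N_\lambda(v)\le CM\lambda^{-1/2-s}$. Hence there is a constant $\lambda_1$ such that, for $\lambda\ge\lambda_1$, the inequality $N_\lambda(v)\le1/4$ implies $N_\lambda(v)\le1/8$. The function $\lambda\mapsto N_\lambda(v)$ is continuous and tends to $0$ at infinity. Therefore $N_{\lambda_1}(v)\le1/8$, and \eqref{boot} with $\lambda=\lambda_1$ gives \eqref{R}.

Finally, let $v_0\in H^s(\T_\ell)$ be arbitrary. We apply the result to its Fourier truncations. For fixed $t$, the solutions converge in $H^s$, and a subsequence of the phases converges in $C^\infty$ by the Arzel\`a--Ascoli theorem. The estimates \eqref{main} pass to the limit. \qed

\section{Passage to the long-period limit}\label{sec:5}

\subsection{Periodic approximation}
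We begin the proof of Theorem \ref{thm:2}. A function $f\in C_c^\infty(\R)$ can be regarded as a function on $\T_\ell$ for large $\ell$. By convergence of Riemann sums,
\begin{equation}\label{Riemann}
\|f\|_{H^\sigma(\T_\ell)}\to\|f\|_{H^\sigma(\R)}\qquad(\ell\to\infty),
\end{equation}
locally uniformly in $\sigma$. We can therefore choose real functions $v_0^N\in C_c^\infty(\R)$ converging to $v_0$ in $H^s(\R)$, and then lengths $\ell_N\to\infty$, such that $v_0^N$ is supported in $(-\ell_N/2,\ell_N/2)$ and
\[
\|v_0^N\|_{H^\sigma(\T_{\ell_N})}\to\|v_0\|_{H^\sigma(\R)}\qquad(-1/2<\sigma\le s).
\]

In general $\ell_N$ is not admissible for $V$. As in \cite{H19}, we adjust the parameters to the torus. Choose $k_j^N\in\frac{2\pi}{\ell_N}\Z$ with $k_j^N\to k_j$, keep the $a_j$, and set $b_j^N=a_{j-1}+k_j^N$. For large $N$ these numbers satisfy \eqref{ab}. Let $U^N$ and $V^N$ be the corresponding functions, with the same $\vt^0$. Then $V^N$ is an exact $\ell_N$-periodic solution. Its derivatives are bounded uniformly in $N$, and $V^N\to V$ locally uniformly together with all derivatives.

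Let $u^N=V^N+v^N$ be the smooth solution on $\T_{\ell_N}$ with $v^N(0)=v_0^N$. We regard $v^N$ as a periodic function on $\R$. From \eqref{veq} we obtain
\begin{equation}\label{mass}
\frac d{dt}\|v^N\|_{L^2(\T_{\ell_N})}^2=-2\int_{\T_{\ell_N}}\del_xV^N\,(v^N)^2\,dx .
\end{equation}
So these norms are bounded on bounded time intervals. For large $N$, Theorem \ref{thm:1} applies with constants independent of $N$. It shows that $v^N(t)$ is bounded in $H^s(J)$, uniformly in $N$, in $t$, and in the unit interval $J$.

\subsection{Proof of Theorem \ref{thm:2}}
For $f\in C_c^\infty(\R)$ we have $\del_x|D|f=O(|x|^{-3})$ at infinity, and
\begin{equation}\label{weak}
\frac d{dt}\int_\R v^Nf\,dx=-\int_\R v^N\,\del_x|D|f\,dx+\int_\R\bigl(2V^Nv^N+(v^N)^2\bigr)f'\,dx .
\end{equation}
The right-hand side is uniformly bounded. Since $s>0$, the Rellich and Arzel\`a--Ascoli theorems give a subsequence such that $v^N(t)\to v(t)$ in $L^2_{\rm loc}(\R)$, locally uniformly in $t$. By \eqref{mass} and Fatou's lemma, $\|v(t)\|_{L^2(\R)}$ is locally bounded, so $v$ is weakly continuous. The tails of the first integral on the right of \eqref{weak} are uniformly small. We can thus pass to the limit, and $v$ solves \eqref{veq} with $v(0)=v_0$. Let $u=V+v$.

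Fix $t$ and $\sigma\in(-1/2,s]$. Let $\theta^N$ be given by Theorem \ref{thm:1} with the exponent $\sigma$, and lift it to a map $\R\to\R^n$ with $\theta^N(0)\in[0,2\pi]^n$. A subsequence converges in $C^\infty_{\rm loc}$ to a map $\theta$, which satisfies the second estimate in \eqref{mainline} by Fatou's lemma. For $f\in C_c^\infty(\R)$, \eqref{main} and \eqref{Riemann} give
\begin{align*}
\Bigl|\int_\R\bigl(u(t)-U(kx+\theta)\bigr)f\,dx\Bigr|
&=\lim_{N\to\infty}\Bigl|\int_\R\bigl(u^N(t)-U^N(k^Nx+\theta^N)\bigr)f\,dx\Bigr|\\
&\le C\|v_0\|_{H^\sigma(\R)}\|f\|_{H^{-\sigma}(\R)} .
\end{align*}
By duality, this proves the first estimate.

Now let $s>3/2$. By \eqref{mainline} and the Sobolev embedding, $u$ and $\del_xu$ are bounded. Suppose that a weakly continuous function $y:[-T,T]\to L^2(\R)$ solves $\del_ty=\del_x(|D|y-\psi y)$, where $\psi$ and $\del_x\psi$ are bounded. Mollifying in $x$ and using the Friedrichs commutator lemma, we obtain
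\begin{equation}\label{energy}
\|y(t)\|_{L^2}^2=\|y(0)\|_{L^2}^2-\int_0^t\!\!\int_\R\del_x\psi\,y^2\,dx\,dt' .
\end{equation}
If $\tilde u$ is a second solution in the stated class, this applies to $y=u-\tilde u$ and $\psi=u+\tilde u$. Gronwall's lemma gives $u=\tilde u$. \qed

\subsection{Strong convergence}
We finally show that no mass is lost in the limit. As in \cite[Section 4]{H19}, we combine pointwise convergence, an identity for the mass, and the Br\'ezis--Lieb lemma \cite{BL83}.

\begin{proposition}
If $s>3/2$, then $\|v^N(t)-v(t)\|_{L^2([-\ell_N/2,\ell_N/2])}\to0$ for every $t\in\R$.
\end{proposition}
\begin{proof}
By uniqueness, the whole sequence converges to $v$ in $L^2_{\rm loc}$. Let $f^N$ be $v^N$ restricted to $[-\ell_N/2,\ell_N/2]$ and extended by zero. Since the $v^N$ are uniformly Lipschitz in $x$, we have $f^N(t)\to v(t)$ pointwise, and also weakly in $L^2(\R)$. The Br\'ezis--Lieb lemma gives
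\[
\mathcal E(t):=\limsup_{N\to\infty}\|f^N(t)-v(t)\|_{L^2}^2=\limsup_{N\to\infty}\|f^N(t)\|_{L^2}^2-\|v(t)\|_{L^2}^2 .
\]
By \eqref{energy} with $y=v$ and $\psi=2V+v$, the identity \eqref{mass} also holds for $v$ and $V$ on $\R$. Since $v\,\del_xV^N\to v\,\del_xV$ in $L^2$, we have
\[
\int_\R\del_xV^N(f^N)^2\,dx-\int_\R\del_xV\,v^2\,dx=\int_\R\del_xV^N(f^N-v)^2\,dx+o(1).
\]
Subtracting the two mass identities and using Fatou's lemma, we find $\mathcal E(t)\le C\bigl|\int_0^t\mathcal E\,dt'\bigr|$. Since $\mathcal E$ is locally bounded, it vanishes.
\end{proof}

\appendix
\section{Time evolution of the exact solutions}\label{sec:A}
We complete the proof of Proposition \ref{prop:V}. Set
\[
g_{pq}=c^TA^pGA^qc,\qquad g=g_{10},\qquad \alpha_q=c^TA^qc,
\]
so that $\alpha_1=\alpha$. By \eqref{DG},
\begin{equation}\label{A1}
Dg_{pq}=g_{p+1,q}-g_{p,q+1}-g_{p0}(g_{1q}-\alpha_{q+1}).
\end{equation}
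We have $V=\alpha-g-\bar g$, and \eqref{Poisson} gives $|g|^2=g_{11}+\overline{g_{11}}-\alpha_2$. Hence, up to additive constants, $\Pi(V^2)=g^2-2\alpha g+2g_{11}$ and
\[
\Pi(|D|V-V^2)=-Dg-g^2+2\alpha g-2g_{11}=-(g_{20}+g_{11}-\alpha g).
\]
Since $V$ is real and $\Pi V=-g$, the equation \eqref{BO} is equivalent to
\begin{equation}\label{A2}
-i\del_tg=D(g_{20}+g_{11}-\alpha g).
\end{equation}
By \eqref{V} and \eqref{QA},
\[
-i\del_tZ=(QA)^2Z-ZA^2=[A^2,Z]-cc^T(A^2-\alpha A)Z-Ac\,c^TAZ .
\]
We multiply by $c^TAG$ on the left and by $Gc$ on the right. This gives
\[
-i\del_tg=g_{30}-g_{12}-g\,(g_{20}-\alpha_2-\alpha g+\alpha^2)-g_{11}(g-\alpha).
\]
On the other hand, \eqref{A1} gives
\begin{align*}
D(g_{20}+g_{11})&=g_{30}-g_{12}-g_{20}(g-\alpha)-g\,(g_{11}-\alpha_2),\\
-\alpha Dg&=-\alpha g_{20}+\alpha g_{11}+\alpha g\,(g-\alpha).
\end{align*}
The sum of these two expressions equals $-i\del_tg$, which proves \eqref{A2}.

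\section{Equivalence of norms}\label{sec:B}

\begin{proof}[Proof of Lemma \ref{lem:neg}]
Let $\hat v(\xi)=\ell^{-1/2}\jb{v,e^{i\xi x}}$ for $\xi\in\kappa\Z$. The square of the Hilbert--Schmidt norm in \eqref{HS} equals
\[
\sum_{\xi\in\kappa\Z}|\hat v(\xi)|^2\ \frac1\ell\sum_{\eta\in\kappa\Z_{\ge0}}\frac1{(\eta+\lambda)(\eta+|\xi|+\lambda)} .
\]
Since $-1<2s\le0$, we have $(\eta+|\xi|+\lambda)^{-1}\le(|\xi|+\lambda)^{2s}(\eta+\lambda)^{-1-2s}$. Comparison with an integral gives $\ell^{-1}\sum_\eta(\eta+\lambda)^{-2-2s}\le K_s^2\lambda^{-1-2s}$ for $\ell,\lambda\ge1$. This proves \eqref{HS}. Under the additional assumptions we obtain
\[
\tfrac12(D+\lambda)\le L_u+\lambda\le\tfrac32(D+\lambda)
\]
as quadratic forms. Then \eqref{equiv} follows from the L\"owner--Heinz inequality.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:pos}]
The embedding $H^{3/4}(\T_\ell)\subset L^\infty$ is uniform in $\ell\ge1$. So for integers $0\le q\le m-1$, the Leibniz rule gives
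\[
\|T_uh\|_{H^q}\le CK\|h\|_{H^{q+3/4}}\le\tfrac12\|h\|_{H^{q+1}}+C\|h\|_{H^q}.
\]
Hence $\|h\|_{H^{q+1}}$ is equivalent to $\|L_uh\|_{H^q}+\|h\|_{H^q}$. Induction on $q$ proves the lemma for integer $\sigma$, and interpolation proves it in general.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AT91} C. J. Amick and J. F. Toland, \emph{Uniqueness and related analytic properties for the Benjamin--Ono equation---a nonlinear Neumann problem in the plane}, Acta Math. \textbf{167} (1991), 107--126.

\bibitem{AN08} J. Angulo Pava and F. Natali, \emph{Positivity properties of the Fourier transform and the stability of periodic travelling-wave solutions}, SIAM J. Math. Anal. \textbf{40} (2008), 1123--1151.

\bibitem{BKV25} R. Badreddine, R. Killip and M. Vi\c{s}an, \emph{Orbital stability of Benjamin--Ono multisolitons}, preprint, 2025.

\bibitem{B67} T. B. Benjamin, \emph{Internal waves of permanent form in fluids of great depth}, J. Fluid Mech. \textbf{29} (1967), 559--592.

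\bibitem{BBSSB83} D. P. Bennett, R. W. Brown, S. E. Stansfield, J. D. Stroughair and J. L. Bona, \emph{The stability of internal solitary waves}, Math. Proc. Cambridge Philos. Soc. \textbf{94} (1983), 351--379.

\bibitem{BK79} T. L. Bock and M. D. Kruskal, \emph{A two-parameter Miura transformation of the Benjamin--Ono equation}, Phys. Lett. A \textbf{74} (1979), 173--176.

\bibitem{BL83} H. Br\'ezis and E. Lieb, \emph{A relation between pointwise convergence of functions and convergence of functionals}, Proc. Amer. Math. Soc. \textbf{88} (1983), 486--490.

\bibitem{BH14} J. C. Bronski and V. M. Hur, \emph{Modulational instability and variational structure}, Stud. Appl. Math. \textbf{132} (2014), 285--331.

\bibitem{BdR26} E. Bukieda and B. de Rijk, \emph{Nonlinear stability of periodic waves in the Korteweg--de Vries equation under localized perturbations}, arXiv:2607.08401.

\bibitem{DKS10} D. Damanik, R. Killip and B. Simon, \emph{Perturbations of orthogonal polynomials with periodic recursion coefficients}, Ann. of Math. \textbf{171} (2010), 1931--2010.

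\bibitem{DK91} S. Yu. Dobrokhotov and I. M. Krichever, \emph{Multi-phase solutions of the Benjamin--Ono equation and their averaging}, Math. Notes \textbf{49} (1991), 583--594.

\bibitem{G23} P. G\'erard, \emph{An explicit formula for the Benjamin--Ono equation}, Tunis. J. Math. \textbf{5} (2023), 593--603.

\bibitem{GK21} P. G\'erard and T. Kappeler, \emph{On the integrability of the Benjamin--Ono equation on the torus}, Comm. Pure Appl. Math. \textbf{74} (2021), 1685--1747.

\bibitem{GKT23} P. G\'erard, T. Kappeler and P. Topalov, \emph{Sharp well-posedness results of the Benjamin--Ono equation in $H^s(\T,\R)$ and qualitative properties of its solutions}, Acta Math. \textbf{231} (2023), 31--88.

\bibitem{H19} M. Hayashi, \emph{Long-period limit of exact periodic traveling wave solutions for the derivative nonlinear Schr\"odinger equation}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{36} (2019), 1331--1360; arXiv:1803.03774.

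\bibitem{KM09} C. E. Kenig and Y. Martel, \emph{Asymptotic stability of solitons for the Benjamin--Ono equation}, Rev. Mat. Iberoam. \textbf{25} (2009), 909--970.

\bibitem{KLV24} R. Killip, T. Laurens and M. Vi\c{s}an, \emph{Sharp well-posedness for the Benjamin--Ono equation}, Invent. Math. \textbf{236} (2024), 999--1054.

\bibitem{M08} L. Molinet, \emph{Global well-posedness in $L^2$ for the periodic Benjamin--Ono equation}, Amer. J. Math. \textbf{130} (2008), 635--683.

\bibitem{N79} A. Nakamura, \emph{B\"acklund transform and conservation laws of the Benjamin--Ono equation}, J. Phys. Soc. Japan \textbf{47} (1979), 1335--1340.

\bibitem{O75} H. Ono, \emph{Algebraic solitary waves in stratified fluids}, J. Phys. Soc. Japan \textbf{39} (1975), 1082--1091.

\bibitem{R18} L. M. Rodrigues, \emph{Linear asymptotic stability and modulation behavior near periodic waves of the Korteweg--de Vries equation}, J. Funct. Anal. \textbf{274} (2018), 2553--2605.

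\bibitem{SI79} J. Satsuma and Y. Ishimori, \emph{Periodic wave and rational soliton solutions of the Benjamin--Ono equation}, J. Phys. Soc. Japan \textbf{46} (1979), 681--687.

\bibitem{S79} J.-C. Saut, \emph{Sur quelques g\'en\'eralisations de l'\'equation de Korteweg--de Vries}, J. Math. Pures Appl. \textbf{58} (1979), 21--61.

\bibitem{SM94} M. D. Spector and T. Miloh, \emph{Stability of nonlinear periodic internal waves in a deep stratified fluid}, SIAM J. Appl. Math. \textbf{54} (1994), 688--707.

\bibitem{T21} B. Talbut, \emph{Low regularity conservation laws for the Benjamin--Ono equation}, Math. Res. Lett. \textbf{28} (2021), 889--905.

\end{thebibliography}

\end{document}
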